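\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\NS}{\mathscr N_\rho}
\begin{document}

\title{Gaussian moments of partitions beyond the propeller bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu_k$ be the expected maximum of $k$ independent standard Gaussian variables. We prove that every measurable partition $\{A_1,\ldots,A_k\}$ of $\R^n$ satisfies
$$\sum_{i=1}^k\frac1{\gamma_n(A_i)}\left\|\int_{A_i}x\,d\gamma_n(x)\right\|^2\le\frac{k\mu_k^2}{k-1},$$
with equality only for the cones of a regular simplex. For sets of equal measure this replaces the constant $\frac9{8\pi}$ of the propeller inequality by the sharp constant $\frac{\mu_k^2}{k-1}$, which is smaller for every $k\ge4$. The measure-constrained Propeller Problem is thus solved for all $k$. We also strengthen both the propeller inequality and its equal-measure version to sharp bounds on noise stability at small positive correlations, uniformly in the dimension. The second of these bounds proves the Standard Simplex Conjecture for any number of sets of equal measure at small positive correlations. No computer assistance is used.
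\end{abstract}
\maketitle

\section{Introduction}

We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the Euclidean scalar product and norm, $\gamma_n$ for the standard Gaussian measure on $\R^n$, and $G$ for a random vector with law $\gamma_n$. The density and distribution function of $\gamma_1$ are $\phi$ and $\Phi$. The Gaussian moment of $A_i\subseteq\R^n$ is $\zeta_i=\int_{A_i}x\,d\gamma_n(x)$, and $\mu_k$ is the expected maximum of $k$ independent standard Gaussian variables.

Let $e_1,\ldots,e_k\in\R^n$ be unit vectors with $\langle e_i,e_j\rangle=-\frac1{k-1}$ for $i\ne j$. The cones $\{x:\langle e_i,x\rangle=\max_j\langle e_j,x\rangle\}$ form a \emph{standard simplex partition}. For $k=3$ this is the \emph{propeller}. Partitions that agree up to null sets are identified.

\begin{theorem}[Main theorem; geometric formulation]\label{thm:main}
Let $k\ge2$ and $n\ge1$. Every measurable partition $\{A_1,\ldots,A_k\}$ of $\R^n$ satisfies
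\begin{equation}\label{eq:main}
\sum_{i=1}^k\frac{\|\zeta_i\|^2}{\gamma_n(A_i)}\le\frac{k\mu_k^2}{k-1},
\end{equation}
where null sets contribute zero. In particular, if $\gamma_n(A_i)=1/k$ for all $i$ then
\begin{equation}\label{eq:balanced}
\sum_{i=1}^k\|\zeta_i\|^2\le\frac{\mu_k^2}{k-1}.
\end{equation}
In both inequalities, equality holds exactly for standard simplex partitions.
\end{theorem}

The Propeller Conjecture of Khot and Naor~\cite{KN} arose from the Kernel Clustering problem. It asserts that every finite measurable partition of $\R^n$ satisfies
\begin{equation}\label{eq:prop}
\sum_{i=1}^k\|\zeta_i\|^2\le\frac9{8\pi}.
\end{equation}
Heilman, Jagannath and Naor~\cite{HJN} proved this for $n=3$ with the help of a computer, and OpenAI~\cite{OAI} proved it for all $n$. Heilman~\cite{Hei26} removed the computer search from the three-dimensional case and showed that equality holds only for the propeller, padded with empty sets. He also records as open, and as seemingly beyond the available methods, the problem of maximizing the left side of~\eqref{eq:prop} over partitions into $k$ sets of equal measure.

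Inequality~\eqref{eq:balanced} solves that problem. Its right side equals $\frac9{8\pi}=0.358\ldots$ for $k=3$ and is strictly smaller for every $k\ge4$, by the equality case of~\eqref{eq:prop}. It is $0.353\ldots$ for $k=4$, $0.338\ldots$ for $k=5$, and $(2+o(1))\frac{\log k}k$ for large $k$. More generally, \eqref{eq:main} improves on~\eqref{eq:prop} whenever $\max_i\gamma_n(A_i)<\frac{9(k-1)}{8\pi k\mu_k^2}$.

Theorem~\ref{thm:main} has two equivalent formulations.

\begin{theorem}[Main theorem; probabilistic formulation]\label{thm:prob}
Every mean zero Gaussian vector $(g_1,\ldots,g_k)$ satisfies
$$\E\max_{i\le k}\Big(g_i-\tfrac12\E g_i^2\Big)\le\frac{k\mu_k^2}{2(k-1)},$$
with equality if and only if $\E g_ig_j=\frac{k\mu_k^2}{(k-1)^2}(k\delta_{ij}-1)$ for all $i,j$.
\end{theorem}

\begin{theorem}[Main theorem; quantization formulation]\label{thm:quant}
For all $u_1,\ldots,u_k\in\R^n$,
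$$\E\min_{i\le k}\|G-u_i\|^2\ge n-\frac{k\mu_k^2}{k-1},$$
with equality if and only if the $u_i$ are the vertices of a regular simplex centered at the origin, of circumradius $\mu_k\sqrt{k/(k-1)}$.
\end{theorem}

The case of Theorem~\ref{thm:prob} in which all variances are equal is the Simplex Mean Width Conjecture, proved by Mulgund~\cite{Mul1,Mul2}. Gou and Long~\cite{GL} recently proved Theorem~\ref{thm:quant} for $k=3$, and they attribute the conjecture for general $k$ to Tarpey. To our knowledge all cases $k\ge4$ were open.

Our second result improves~\eqref{eq:prop} with no restriction on the measures. Let $X,Y$ be jointly Gaussian with law $\gamma_n$ and $\E X_aY_b=\rho\delta_{ab}$, and put
$$\NS(A_1,\ldots,A_k)=\sum_{i=1}^k\big(\Pr[X\in A_i,\ Y\in A_i]-\gamma_n(A_i)^2\big)=\rho\sum_{i=1}^k\|\zeta_i\|^2+O(\rho^2).$$

\begin{theorem}\label{thm:noise}
For every $k\ge3$ there is $\rho_k>0$ such that the following hold for all $0<\rho\le\rho_k$, all $n$, and all measurable partitions $\{A_1,\ldots,A_k\}$ of $\R^n$.
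\begin{itemize}
\item[(a)] $\NS(A_1,\ldots,A_k)$ is at most its value at the propeller. Equality holds only for the propeller, padded with empty sets.
\item[(b)] If $\gamma_n(A_i)=1/k$ for all $i$, then $\NS(A_1,\ldots,A_k)$ is at most its value at a standard simplex partition into $k$ sets. Equality holds only for such partitions.
\end{itemize}
\end{theorem}

Dividing (a) by $\rho$ and letting $\rho\to0$ recovers~\eqref{eq:prop}. The proof of (a) uses~\eqref{eq:prop} and its equality case as inputs, so it is not a new proof of the Propeller Conjecture. Part (b) is the Standard Simplex Conjecture of Isaksson and Mossel~\cite{IM} for small $\rho>0$. For three sets this is known~\cite{Hei14,HT}, and the idea of perturbing from the moment problem goes back to~\cite{Hei14}. For four or more sets the conjecture is listed as open in~\cite{Hei26}.

The proof of Theorem~\ref{thm:main} adapts the method by which Jin, Li, Tan and Wang~\cite{JLTW} proved the spherical cap conjecture. They reflect one facet onto an adjacent one and obtain a convexity inequality that reverses the Cauchy--Schwarz inequality for a positive semidefinite matrix of first variations. Their points lie on a sphere, so the reflection preserves the measure. Our points are unconstrained, and the wall between two cells need not pass through the origin. The new observation is that the reflection then changes the Gaussian density by a log-affine factor, and that the resulting error cancels because each point is the centroid of its cell.

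Section~\ref{sec:overview} reduces the main theorem to two propositions, which are proved in Section~\ref{sec:identities}. Section~\ref{sec:noise} proves Theorem~\ref{thm:noise}, and Section~\ref{sec:local} discusses local optima.

\section{An overview of the proof of Theorem~\ref{thm:main}}\label{sec:overview}

For $u=(u_1,\ldots,u_k)\in(\R^n)^k$ define
$$S_i(x)=\langle u_i,x\rangle-\tfrac12\|u_i\|^2,\qquad\Psi(u)=\E\max_iS_i(G)=\tfrac12\Big(n-\E\min_i\|G-u_i\|^2\Big).$$
Theorems~\ref{thm:prob} and~\ref{thm:quant} are the same statement about $\Psi$. For any partition,
\begin{equation}\label{eq:dual}
\Psi(u)\ge\sum_{i=1}^k\int_{A_i}S_i\,d\gamma_n=\sum_{i=1}^k\Big(\langle u_i,\zeta_i\rangle-\tfrac12\gamma_n(A_i)\|u_i\|^2\Big),
\end{equation}
with equality exactly when almost every point of each $A_i$ has $u_i$ as a nearest point. If $\gamma_n(A_i)>0$, the $i$th summand has the unique maximizer $u_i=\zeta_i/\gamma_n(A_i)$, and its maximum is $\|\zeta_i\|^2/(2\gamma_n(A_i))$. Hence Theorem~\ref{thm:main} is equivalent to Theorem~\ref{thm:quant}, equality cases included. Since $\Psi$ depends only on the Gram matrix of $u$, we may take $n=k$.

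The supremum of $\Psi$ is attained. Indeed, pass to a maximizing sequence in which every point converges or tends to infinity. By Fatou's lemma some point converges, and the finite limits, with repetitions if necessary, form a maximizer.

Fix a maximizer $u$. Its points are distinct, since moving a repeated point to a new location strictly increases $\Psi$. From now on
$$A_i=\{x:S_i(x)=\max_jS_j(x)\},\qquad p_i=\gamma_n(A_i).$$
These Voronoi cells are convex polyhedra with nonempty interior. By~\eqref{eq:dual},
\begin{equation}\label{eq:centroid}
\zeta_i=p_iu_i\qquad(1\le i\le k).
\end{equation}
For $i\ne j$, let $w_{ij}$ be the integral of the Gaussian density over the wall $A_i\cap A_j$, with respect to $(n-1)$-dimensional area, divided by $\|u_i-u_j\|$. Call $i,j$ \emph{adjacent} if $w_{ij}>0$. The adjacency graph is connected, because a generic segment between two cells passes from cell to cell through $(n-1)$-dimensional walls. The divergence theorem gives
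\begin{equation}\label{eq:div}
\zeta_i=\sum_{j\ne i}w_{ij}(u_i-u_j).
\end{equation}
Define a symmetric matrix $K$ by
$$K_{ij}=w_{ij}\quad(i\ne j),\qquad K_{ii}=p_i-\sum_{j\ne i}w_{ij}.$$

\begin{prop}\label{prop:psd}
The matrix $K$ is positive semidefinite.
\end{prop}

\begin{prop}[Reflection inequality]\label{prop:mirror}
If $i,j$ are adjacent and $K_{ii},K_{jj}>0$, then $K_{ii}K_{jj}\le w_{ij}^2$. If equality holds, then $p_i=p_j$, and $\|u_l-u_i\|=\|u_l-u_j\|$ for every $l$ adjacent to both $i$ and $j$.
\end{prop}

\begin{proof}[Proof of Theorems~\ref{thm:main}--\ref{thm:quant}]
By Proposition~\ref{prop:psd}, $K$ is the Gram matrix of some vectors $y_1,\ldots,y_k$. For adjacent $i,j$ we have $K_{ii}K_{jj}\ge w_{ij}^2>0$, and Proposition~\ref{prop:mirror} forces equality. So $y_i$ is a positive multiple of $y_j$. By connectivity this holds for all $i,j$, and therefore every pair is adjacent.

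The equality case of Proposition~\ref{prop:mirror} now shows that all $p_i$ are equal and that the $u_i$ form a regular simplex. By~\eqref{eq:centroid}, $\sum_iu_i=0$. Thus $u_i=\sigma e_i$ with $e_i$ as in the introduction, and
$$\Psi(u)=\sigma\mu_k\sqrt{k/(k-1)}-\sigma^2/2.$$
Maximality gives $\sigma=\mu_k\sqrt{k/(k-1)}$ and $\Psi(u)=\frac{k\mu_k^2}{2(k-1)}$.
\end{proof}

\section{Proofs of the basic estimates}\label{sec:identities}

We use the following standard consequence of Fubini's theorem. Let $\ell_1,\ldots,\ell_N$ be nonconstant affine functions with distinct zero sets. Then the Gaussian measure of $\{\ell_l+h_l\ge0\ \forall l\}$ is continuously differentiable in $h$ near $0$. Its $l$th partial derivative at $0$ is the integral of the Gaussian density over the face $\{\ell_l=0\}$, divided by $\|\nabla\ell_l\|$. This applies to every $A_i$, since the bisectors between $u_i$ and the other points are distinct hyperplanes.

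\begin{proof}[Proof of Proposition~\ref{prop:psd}]
Let $H(h)=\E\max_i(S_i(G)+h_i)$ for $h\in\R^k$. The derivative $\partial_iH(h)$ is the probability that the maximum occurs at $i$. So $H$ is Lipschitz and is $C^2$ near $0$, with
$$\partial_iH(0)=p_i,\qquad\langle\nabla^2H(0)\eta,\eta\rangle=\sum_{i<j}w_{ij}(\eta_i-\eta_j)^2.$$
Since $\sum_ip_iu_i=0$ and $n=k$, some unit vector $e$ is orthogonal to all the $u_i$. The variable $T=\langle e,G\rangle$ is independent of $(S_i(G))_i$. For $\eta\in\R^k$, Taylor's formula and dominated convergence give
$$\Psi\big((u_i+\e\eta_ie)_i\big)=\E H\big((\e\eta_iT-\tfrac12\e^2\eta_i^2)_i\big)=\Psi(u)-\tfrac12\e^2\langle K\eta,\eta\rangle+o(\e^2).$$
As $u$ is a maximizer, $\langle K\eta,\eta\rangle\ge0$.
\end{proof}

Proposition~\ref{prop:mirror} requires two lemmas. The first is a case of Dubuc's description of equality in the Pr\'ekopa--Leindler inequality~\cite{Dub}. We give a short proof in the manner of Maurey~\cite{Mau}. The inequality itself (see~\cite{BL}) says that if nonnegative measurable functions satisfy $f(\frac{x+y}2)^2\ge f_0(x)f_1(y)$ for all $x,y$, then $(\int f)^2\ge\int f_0\int f_1$.

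\begin{lemma}\label{lem:PL}
Let $D_0,D_1,D\subseteq\R^m$ be Borel sets of positive measure with $\frac12(D_0+D_1)\subseteq D$. Then $\gamma_m(D)^2\ge\gamma_m(D_0)\gamma_m(D_1)$. Equality implies that $D_0=D_1$ up to a null set.
\end{lemma}

\begin{proof}
Let $\psi$ be bounded and $1$-Lipschitz, and let $\e\in\R$. Then
$$-\Big\|\frac{x+y}2\Big\|^2+\frac{\|x\|^2+\|y\|^2}2=\frac{\|x-y\|^2}4\ge\e\psi(x)-\e\psi(y)-\e^2.$$
The Pr\'ekopa--Leindler inequality gives
$$\gamma_m(D)^2\ge e^{-\e^2}\int_{D_0}e^{\e\psi}d\gamma_m\int_{D_1}e^{-\e\psi}d\gamma_m.$$
The first claim is the case $\e=0$. If equality holds there, the derivative of the right side vanishes at $\e=0$. So every such $\psi$ has the same Gaussian average over $D_0$ as over $D_1$.
\end{proof}

The second lemma plays the role of the convexity inequality in~\cite[Sec.~3]{JLTW}. It is a differential form, with a remainder term, of the limiting case of Ball's theorem on radial integrals of log-concave functions~\cite{Bal}.

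\begin{lemma}\label{lem:rays}
For $r=1,2$, let $0<\tau_r\le\infty$ and let $F_r:[0,\tau_r)\to(0,\infty)$ be integrable and locally Lipschitz, with $F_1(0)=F_2(0)=F_0$. Let $\alpha_r$ be a function with $P_r=-\int_0^{\tau_r}\alpha_rF_r\in(0,\infty)$. Suppose that for $\{r,r'\}=\{1,2\}$, almost every $s\in(0,\tau_r)$ and every $t\in(0,\tau_{r'})$,
\begin{equation}\label{eq:tangent}
\log\frac{F_{r'}(t)}{F_r(s)}\le t\alpha_r(s)-s\frac{F_r'(s)}{F_r(s)}-\frac{(t-s)^2}2.
\end{equation}
Then $P_1P_2\le F_0^2$. If equality holds, then $\tau_1=\tau_2$, $F_1=F_2$, and~\eqref{eq:tangent} with $r=1$ and $t=s$ is an equality for almost every $s$.
\end{lemma}

\begin{proof}
Define an increasing $C^1$ bijection $T:(0,\tau_1)\to(0,\tau_2)$ by
$$\int_s^{\tau_1}F_1(x)\frac{dx}x=\int_{T(s)}^{\tau_2}F_2(x)\frac{dx}x,$$
and put $R(s)=T(s)/s$. As $s\to0$ we have $\int_s^{\tau_r}F_r(x)\frac{dx}x=-F_0\log s+c_r+o(1)$ for some constants $c_r$. So $R(s)$ tends to a limit $R_0\in(0,\infty)$.

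Differentiate the definition of $T$, and use $x-1\ge\log x$ and~\eqref{eq:tangent}. For almost every $s$,
$$s\frac{R'}R=\frac{F_1(s)}{F_2(T)}-1\ge\log\frac{F_1(s)}{F_2(T)}\ge-T\alpha_1+s\frac{F_1'}{F_1}+\frac{(T-s)^2}2.$$
Multiplying by $F_1/T$ and rearranging,
$$\Big(\frac{F_1}R\Big)'\le\alpha_1F_1-F_1\frac{(T-s)^2}{2T}.$$
Since $F_1/R\ge0$, integration yields
\begin{equation}\label{eq:onesided}
P_1\le\frac{F_0}{R_0}-\int_0^{\tau_1}F_1(s)\frac{(T(s)-s)^2}{2T(s)}\,ds.
\end{equation}
Exchanging the indices replaces $T$ by $T^{-1}$ and gives $P_2\le F_0R_0$. Hence $P_1P_2\le F_0^2$.

If equality holds, then $P_1=F_0/R_0$, so $T(s)=s$ by~\eqref{eq:onesided}. Thus $\tau_1=\tau_2$, $F_1=F_2$ and $P_1=F_0$. At $t=s$, inequality~\eqref{eq:tangent} reads $\alpha_1F_1-F_1'\ge0$. The integral of this function is at most $F_0-P_1=0$, so it vanishes almost everywhere.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mirror}]
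Put $d=\|u_i-u_j\|$, $\nu=(u_i-u_j)/d$ and $s_0=\frac12\langle u_i+u_j,\nu\rangle$. Write points of $\R^n$ as $x=y+(s_0+s)\nu$ with $y\in\nu^\perp$, so that $S_i-S_j=ds$. For $l\notin\{i,j\}$ there is an affine function $\ell_l$ on $\nu^\perp$ such that
$$S_i-S_l=\ell_l(y)+sa_l,\qquad S_j-S_l=\ell_l(y)-sb_l,$$
where $a_l=\langle u_i-u_l,\nu\rangle$ and $b_l=d-a_l$. Let $J$ be the set of $l$ for which $\ell_l$ is not constant. For $h\in\R^J$ set
$$D(h)=\{y:\ell_l(y)+h_l\ge0\ \forall l\in J\},\qquad g(h)=\gamma_{n-1}(D(h)).$$
The function $g$ is Lipschitz, and it is log-concave by Lemma~\ref{lem:PL}.

Let $\tau_1=\sup_{A_i}s$ and $\tau_2=\sup_{A_j}(-s)$, and write $a=(a_l)_{l\in J}$, $b=(b_l)_{l\in J}$. The constraints with $l\notin J$ restrict only the range of $s$. So the section of $A_i$ at height $s\in[0,\tau_1)$ is $D(sa)$, and the section of $A_j$ at height $-t\in(-\tau_2,0]$ is $D(tb)$. These sections have positive measure by convexity and adjacency. Define
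$$F_1(s)=\phi(s+s_0)g(sa),\qquad F_2(t)=\phi(t-s_0)g(tb).$$
Then $F_1(0)=F_2(0)=dw_{ij}$. The point $u_i$ has height $s=d/2$, so~\eqref{eq:centroid} gives
\begin{equation}\label{eq:moments}
\int_0^{\tau_1}F_1=p_i,\qquad\int_0^{\tau_1}sF_1(s)\,ds=\frac{p_id}2.
\end{equation}

\medskip\noindent{\bf (Step 1: the hypothesis of Lemma~\ref{lem:rays}.)}
The bisectors bounding $A_i$ are distinct, so the hyperplanes $\{\ell_l+sa_l=0\}$, $l\in J$, are distinct for all but finitely many $s$. For these $s$ the function $g$ is differentiable at $sa$, and
\begin{equation}\label{eq:concave}
\log g(tb)-\log g(sa)\le\langle\nabla\log g(sa),tb-sa\rangle.
\end{equation}
We also have the identity
$$\log\frac{\phi(t-s_0)}{\phi(s+s_0)}=t(s_0-s)+s(s+s_0)-\frac{(t-s)^2}2.$$
Adding the two gives~\eqref{eq:tangent} for $r=1$, with
$$\alpha_1(s)=\langle\nabla\log g(sa),b\rangle+s_0-s.$$
The case $r=2$ is symmetric, with $a,b$ exchanged and $s_0$ replaced by $-s_0$.

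\medskip\noindent{\bf (Step 2: the integrals $P_r$.)}
For $l\in J$, the coarea formula on $A_i\cap A_l$ gives $\int_0^{\tau_1}\phi(s+s_0)\partial_lg(sa)\,ds=w_{il}$. Suppose that $l\notin J$ and $w_{il}>0$. The constant $\ell_l$ is nonnegative, because $A_i\cap A_j\ne\emptyset$, and $\ell_l+sa_l=0$ for some $s>0$. So $a_l\le0$ and $b_l>0$. Using~\eqref{eq:moments},
$$P_1=p_i\Big(\frac d2-s_0\Big)-\sum_{l\in J}w_{il}b_l\ge p_i\Big(\frac d2-s_0\Big)-\sum_{l\ne i,j}w_{il}b_l.$$
The $\nu$-components of~\eqref{eq:centroid} and~\eqref{eq:div} give
$$p_i\Big(\frac d2+s_0\Big)=dw_{ij}+\sum_{l\ne i,j}w_{il}a_l.$$
When we add these two relations, $s_0$ cancels. As $a_l+b_l=d$, we obtain
$$P_1\ge dp_i-d\sum_{l\ne i}w_{il}=dK_{ii}.$$
In the same way $P_2\ge dK_{jj}$. Lemma~\ref{lem:rays} now gives $d^2K_{ii}K_{jj}\le P_1P_2\le d^2w_{ij}^2$.

\medskip\noindent{\bf (Step 3: equality.)}
If $K_{ii}K_{jj}=w_{ij}^2$, then $F_1=F_2$, so $p_i=p_j$. Moreover, \eqref{eq:concave} with $t=s$ is an equality for almost every $s$. For such $s$ the concave function $\log g$ is affine on the segment $[sa,sb]$, and Lemma~\ref{lem:PL} gives $D(sa)=D(sb)$. So the closed convex sets $A_i$ and $A_j$ are mirror images in the hyperplane $\{s=0\}$.

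Let $l$ be adjacent to both $i$ and $j$, and choose a point of $A_i\cap A_l$ with $s>0$. There $\ell_l(y)+sa_l=0$. Its mirror image lies in $A_j$, so $\ell_l(y)+sb_l\ge0$. Thus $b_l\ge a_l$, and by symmetry $a_l=b_l$. This says that $\|u_l-u_i\|=\|u_l-u_j\|$.
\end{proof}

\section{Small correlations}\label{sec:noise}

We prove both parts of Theorem~\ref{thm:noise} together. Put $m=3$ in case (a) and $m=k$ in case (b). A \emph{model} is a standard simplex partition into $m$ sets, padded with $k-m$ empty sets and labeled in any order. Taking a product with a Euclidean space, we may assume that $n\ge k$. The constants $c,C>0$ depend only on $k$. For a list of vectors we write $\|v\|^2=\sum_i\|v_i\|^2$.

Consider a model whose first $m$ sets are nonempty. Let $z_1,\ldots,z_k$ be its moments and $V$ their span. With $\kappa=\mu_m/(m-1)$, we may identify $V$ with $\mathbf1^\perp\subseteq\R^m$ so that $z_i$, for $i\le m$, is $\kappa$ times the projection of the $i$th coordinate vector. Put $W=\|z\|^2=\kappa\mu_m$.

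We first show that the maximum of the moment problem is nondegenerate. Call $v\in(\R^n)^k$ \emph{normal} if $\sum_iv_i=0$ and the matrix $\sum_iv_i\otimes z_i$ is symmetric.

\begin{lemma}\label{lem:hess}
There are $\eta,\e_0>0$, depending only on $k$, and a linear map $v\mapsto h\in\mathbf1^\perp\subseteq\R^k$ of norm at most $C$, which is zero in case (a), such that every normal $v$ with $\|v\|\le\e_0$ satisfies
$$\E\max_i\big(\langle z_i+v_i,G\rangle+h_i\big)\le W+\sum_i\langle z_i,v_i\rangle+\frac{1-\eta}2\|v\|^2.$$
\end{lemma}

\begin{proof}
Let $\bar v$ be the mean of $v_1,\ldots,v_m$. There is a linear map $B:V\to\R^n$ with $v_i-\bar v=Bz_i$ for $i\le m$. Since $\sum_iz_i\otimes z_i$ is $\kappa^2$ times the projection onto $V$, normality implies that $B$ is a symmetric operator on $V$. Extend it to $\R^m$ by $B\mathbf1=0$. Then $\sum_i\langle z_i,v_i\rangle=\kappa^2\operatorname{tr}B$ and $\kappa^2\|B\|^2\le\|v\|^2$, in the Hilbert--Schmidt norm.

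In case (a), the indices $l>3$ add at most
$$\sum_{l>3}\E\Big(\langle v_l-\bar v,G\rangle-\max_{i\le3}\langle(I+B)z_i,G\rangle\Big)_+$$
to the expected maximum. Let $G_V$ be the projection of $G$ onto the plane $V$. For small $v$, each integrand is at most $(C\|v\||T|-c\|G_V\|)_+$, where $T$ is a standard Gaussian variable independent of $G_V$. So the sum is $O(\|v\|^3)$, and it remains to treat the first $m$ indices.

Let $M(\Sigma,h)=\E\max_{i\le m}(\xi_i+h_i)$, where $\xi$ is centered Gaussian with covariance $\Sigma$. This function is smooth near $(I,0)$ and satisfies the heat equation $\partial_\Sigma M=\frac12\nabla_h^2M$. By symmetry and scaling, $\nabla_h^2M(I,0)$ is $\kappa$ times the projection onto $\mathbf1^\perp$. So for $h\perp\mathbf1$ with $\|h\|\le C\|B\|$, the expected maximum over $i\le m$, with shifts $\kappa h_i$, is
$$\kappa M\big((I+B)^2,h\big)=W+\kappa^2\operatorname{tr}B+\frac{\kappa^2}2\|B\|^2+\frac\kappa2q(B,h)+O(\|B\|^3),$$
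where $q(B,h)=\frac{d^2}{d\e^2}M(I+2\e B,\e h)\big|_{\e=0}$. It suffices to choose $h$ linearly in $B$, with $h=0$ when $m=3$, so that $q(B,h)\le-c\|B\|^2$.

Since $m\ge3$, we can write uniquely
$$B=\beta I+\operatorname{diag}(\omega)+B'+(\mathbf1\otimes y+y\otimes\mathbf1),$$
where $\omega\perp\mathbf1$, and $B'$ is symmetric with zero diagonal and zero row sums. The last summand does not affect the law of the differences $\xi_i-\xi_j$, so it does not affect $q$. Also $\|B\|^2\le C(\beta^2+\|\omega\|^2+\|B'\|^2)$. Take $h=\tau\omega$, with $\tau\in\R$ to be chosen. By permutation invariance, $q$ has no cross terms between $\beta$, $\omega$ and $B'$. We compute the three remaining terms.

\smallskip
(i) Since $M((1+2\e\beta)I,0)=\mu_m\sqrt{1+2\e\beta}$, the first term is $-\mu_m\beta^2$.

\smallskip
(ii) The matrix $B'$ vanishes if $m=3$. For $m\ge4$ its term is $\sum B'_{ij}B'_{rs}\partial_i\partial_j\partial_r\partial_sM(I,0)$, where
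$$M(I,h)=\int_\R\Big(\mathbf1_{t>0}-\prod_i\Phi(t-h_i)\Big)dt.$$
The sums of $B'_{ij}B'_{rs}$ over pairs sharing two, one and no indices are $2\|B'\|^2$, $-4\|B'\|^2$ and $2\|B'\|^2$. The term therefore equals
$$-2\|B'\|^2\int_\R\Phi^{m-4}(\Phi\phi'-\phi^2)^2\,dt.$$
The integral is positive.

\smallskip
(iii) For the term in $\omega$, replace $\Phi(t-h_i)$ above by $\Phi\big((t-\e\tau\omega_i)/\sqrt{1+2\e\omega_i}\big)$. The logarithm of the product has zero derivative at $\e=0$, because $\omega\perp\mathbf1$. With $\lambda=\phi/\Phi$, the second derivative of $M$ is
$$\|\omega\|^2\int_\R\Phi^{m-1}\phi\,\big[(t+\lambda)(t+\tau)^2-2(t+\tau)-t\big]dt=\|\omega\|^2\int_\R\Phi^{m-2}\phi^2\big[m(t+\tau)^2-(m-1)\big]dt.$$
Here we integrated by parts, using $(\Phi^{m-1}\phi)'=((m-1)\lambda-t)\Phi^{m-1}\phi$. The probability density proportional to $\Phi^{m-2}\phi^2$ has the form $e^{-U}$ with $U''\ge2$. Its variance is thus at most $\frac12$, by the Brascamp--Lieb inequality~\cite{BL}. If $-\tau$ is its mean, the integral is negative, since $m/2<m-1$. For $m=3$ we take $\tau=0$ instead. As $\Phi-\frac12$ is odd, the integral is then $-\frac14\int\phi^2<0$.
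\end{proof}

Let $f^*$ be the vector of indicator functions of the model, and let $T_\rho$ be the Ornstein--Uhlenbeck operator, $T_\rho f(x)=\E f(\rho x+\sqrt{1-\rho^2}\,G)$. Put $g=(T_\rho f^*-\E f^*)/\rho$. Write points of $\R^n$ as $(x,y)\in V\times V^\perp$, and let $j(x)$ be the index of the model cell containing $x$. Define
$$\Gamma_i(x)=g_{j(x)}(x)-g_i(x).$$

\begin{lemma}\label{lem:gap}
For $0<\rho\le\frac14$ and all $i$, we have $\Gamma_i(x)\ge e^{-C\rho(1+\|x\|^2)}\langle z_{j(x)}-z_i,x\rangle\ge0$.
\end{lemma}

\begin{proof}
Let $j=j(x)$, and first suppose that $i\le m$ and $i\ne j$. Put $\nu=(z_j-z_i)/\|z_j-z_i\|$, and write $\tilde x=\rho x/\sqrt{1-\rho^2}=s\nu+x'$ with $x'\perp\nu$. Then $s\ge0$. Reflection in $\nu^\perp$ exchanges the model cones $i$ and $j$, so
$$\rho\Gamma_i(x)=2e^{-\|\tilde x\|^2/2}\int f_j^*(\xi)\sinh(s\langle\xi,\nu\rangle)e^{\langle x',\xi\rangle}\,d\gamma_n(\xi).$$
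On the cone $j$ we have $\langle\xi,\nu\rangle\ge0$. By $\sinh t\ge t$ for $t\ge0$ and Jensen's inequality, the right side is at least
$$2s\langle z_j,\nu\rangle e^{-\|\tilde x\|^2/2-C\|\tilde x\|}.$$
Since $2s\langle z_j,\nu\rangle=\langle z_j-z_i,\tilde x\rangle$, the claim follows. For $i>m$, both $g_i=0$ and $z_i=0$ are the averages of the corresponding quantities over the first $m$ indices. So this case follows by averaging.
\end{proof}

For $w:\R^n\to\R^k$ and $\theta>0$, define the nonnegative function
$$\Lambda_\theta(w)=\max_i\big(w_i-w_{j(x)}-\theta\Gamma_i\big).$$

\begin{lemma}\label{lem:wall}
There is a bounded function $\e(R)$, depending only on $k$ and tending to $0$ as $R\to\infty$, with the following property. If $\rho\le c$ and $|w_i(x,y)|\le\beta(y)e^{\|x\|^2/10}$ for all $i$, then
$$\int_{\|x\|\ge R}\Lambda_\theta(w)\,d\gamma_n\le\frac{\e(R)}\theta\int\beta^2\,d\gamma_n\qquad(R\ge0).$$
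\end{lemma}

\begin{proof}
By Lemma~\ref{lem:gap}, for $i\ne j(x)$ we have $\Gamma_i(x)\ge ce^{-\|x\|^2/10}\operatorname{dist}(x,H)$. Here $H$ is one of the finitely many hyperplanes of $V$ that contain walls of the model. Fix $y$. On the sphere $\|x\|=r$, the function $\Lambda_\theta(w)$ is at most $2\beta e^{r^2/10}$. It vanishes except within distance $C\beta e^{r^2/5}/\theta$ of these hyperplanes, and that set is a fraction at most $C\beta e^{r^2/5}/(\theta r)$ of the sphere. Integrate in polar coordinates on $V$, and then in $y$. This proves the claim with $\e(R)=C\int_R^\infty r^{m-3}e^{-r^2/5}dr$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:noise}]
Let $f$ be the vector of indicator functions of a partition, with equal measures in case (b). Suppose that $\NS(f)$ is at least the value of a model. We show that $f$ is a model if $\rho$ is small enough. Let $\Pi_d$ be the projection onto Hermite polynomials of degree $d$. Then
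$$\NS(f)=\sum_{d\ge1}\rho^d\|\Pi_df\|_2^2,\qquad\|\Pi_1f\|_2^2=\|\zeta\|^2.$$
Hence $W-\rho\le\|\zeta\|^2\le W$, where the upper bound is~\eqref{eq:prop} or~\eqref{eq:balanced}.

\medskip\noindent{\bf (Step 1: a nearby model.)}
The distance from $\zeta$ to the moment lists of the models tends to $0$ with $\rho$, uniformly in $n$ and $f$. To see this, take any sequence with $\rho\to0$, rotate the moments into $\R^k$, and pass to a limit $\zeta^\infty$. Then $\|\zeta^\infty\|^2=W$.

In case (b), \eqref{eq:dual} gives $\Psi(k\zeta^\infty)\ge kW/2$. By Theorem~\ref{thm:quant}, $\zeta^\infty$ is the moment list of a model.

In case (a), let $\zeta'$ be the moment list of a partition that assigns each $x$ to an index maximizing $\langle\zeta_i^\infty,x\rangle$. Passing to the limit in $\|\zeta\|^2\le\E\max_i\langle\zeta_i,G\rangle$ gives $W\le\sum_i\langle\zeta_i^\infty,\zeta_i'\rangle$. By~\eqref{eq:prop}, $\|\zeta'\|^2\le W$, so $\zeta'=\zeta^\infty$. The equality case of~\eqref{eq:prop} shows that this is the moment list of a model.

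Choose a model $f^*$ whose moment list $z$ is nearest to $\zeta$, and put $v=\zeta-z$. Minimality under rotations shows that $v$ is normal. For small $\rho$ we have $\|v\|\le\e_0/2$. Let $h$ be given by Lemma~\ref{lem:hess}.

\medskip\noindent{\bf (Step 2: expansion around the model.)}
Put
$$\Delta=f-f^*,\qquad N^2=\sum_{d\ge1}\rho^{d-1}\|\Pi_d\Delta\|_2^2\ge\|v\|^2.$$
Since $\NS$ is a quadratic form,
\begin{equation}\label{eq:expand}
\frac{\NS(f)-\NS(f^*)}\rho=N^2-2\int\sum_if_i\Gamma_i\,d\gamma_n.
\end{equation}
Define $a=\Pi_1\Delta+h$, so that $a_i=\langle v_i,\cdot\rangle+h_i$, and $b=\sum_{d\ge2}\rho^{d-1}\Pi_d\Delta$. Either $h=0$ or $\Delta$ has mean zero, so $\int\langle\Delta,a+b\rangle\,d\gamma_n=N^2$. For $0<\delta\le\frac14$ we have, pointwise,
$$\langle\Delta,a+b\rangle-\sum_if_i\Gamma_i\le\Lambda_1(a+b)\le\Lambda_{1-\delta}(a)+\Lambda_\delta(b).$$
By~\eqref{eq:expand},
\begin{equation}\label{eq:key}
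\frac{\NS(f)-\NS(f^*)}\rho\le2\int\big(\Lambda_{1-\delta}(a)+\Lambda_\delta(b)\big)d\gamma_n-N^2.
\end{equation}

\medskip\noindent{\bf (Step 3: the term $b$.)}
Expand $b_i(x,y)=\sum_\alpha H_\alpha(x)b_{i,\alpha}(y)$ in the orthonormal Hermite basis of $V$. Mehler's formula gives $\sum_\alpha4^{-|\alpha|}H_\alpha(x)^2=Ce^{\|x\|^2/5}$. By the Cauchy--Schwarz inequality, $b$ satisfies the hypothesis of Lemma~\ref{lem:wall} with $\beta^2=C\sum_{i,\alpha}4^{|\alpha|}b_{i,\alpha}^2$. For $\rho\le\frac14$,
$$\int\beta^2\,d\gamma_n\le C\sum_{d\ge2}4^d\rho^{2d-2}\|\Pi_d\Delta\|_2^2\le C\rho N^2.$$
Thus $\int\Lambda_\delta(b)\,d\gamma_n\le C\rho N^2/\delta$.

\medskip\noindent{\bf (Step 4: the term $a$.)}
Lemma~\ref{lem:wall} applies to $a$ with $\beta(y)=C(\|v\|+\sum_i|\langle v_i,y\rangle|)$. So the region $\|x\|\ge R$ contributes at most $C\e(R)N^2$ to $\int\Lambda_{1-\delta}(a)\,d\gamma_n$.

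Put $\theta=1-2\delta$. If $\rho$ is small in terms of $\delta$ and $R$, then Lemma~\ref{lem:gap} shows that on $\|x\|\le R$,
$$\Lambda_{1-\delta}(a)\le\max_i\big(a_i-a_{j(x)}-\theta\langle z_{j(x)}-z_i,x\rangle\big).$$
The right side is nonnegative everywhere. By Lemma~\ref{lem:hess} applied to $v/\theta$, its integral over $\R^n$ is
$$\theta\Big(\E\max_i\big(\langle z_i+v_i/\theta,G\rangle+h_i/\theta\big)-W\Big)-\sum_i\langle z_i,v_i\rangle\le\frac{1-\eta}{2\theta}\|v\|^2.$$

\medskip
Substituting Steps 3 and 4 into~\eqref{eq:key},
$$0\le\frac{\NS(f)-\NS(f^*)}\rho\le\Big(\frac{1-\eta}{1-2\delta}-1+C\e(R)+\frac{C\rho}\delta\Big)N^2.$$
Choose $\delta$ small, then $R$ large, and then $\rho_k$ small, so that the coefficient of $N^2$ is negative for $\rho\le\rho_k$. None of these choices depends on $n$. It follows that $N=0$, so $\|\zeta\|^2=W$. By the equality case of~\eqref{eq:prop} or~\eqref{eq:balanced}, $f$ is a model.
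\end{proof}

\section{Local optima}\label{sec:local}

The proof of Theorem~\ref{thm:quant} uses maximality to show that the points are distinct, that they are the centroids of their cells, and that $K$ is positive semidefinite. Each of these follows from arbitrarily small perturbations when $n\ge k$. So in these dimensions every local minimizer of the $k$-means objective $\E\min_i\|G-u_i\|^2$ is a global minimizer.

Two questions are left open here. We do not determine the maximum of $\sum_i\|\zeta_i\|^2$ for prescribed unequal measures. Also, because Step 1 of the last proof uses compactness, we obtain no explicit value for $\rho_k$.

\end{document}
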